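\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\pa}{\partial}

\title{On the classification of tetrahedron maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The star-triangle map, which governs discrete asymptotic nets, and the
symmetric discrete Darboux system, which is the spherical law of cosines, are
two of the basic integrable systems of discrete differential geometry. Both are
consistent on a four-dimensional cube or, equivalently, solve the functional
tetrahedron equation. We prove that, up to reparametrization of the fields,
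every nondegenerate scalar analytic solution of this equation is either linear
or one of these two maps. No symmetry, rationality or Lax representation is
assumed. We also show that every nondegenerate consistent scalar map in
dimension four or higher is linear.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

This paper is concerned with integrable three-dimensional lattice systems whose
unknowns are scalars attached to elementary quadrilaterals. The guiding example
comes from discrete A-nets, that is, quadrilateral nets with planar vertex
stars. The Moutard coefficients $a^{ij}=-a^{ji}$ of an A-net evolve according
to the \emph{star-triangle map}
\begin{equation}
a^{ij}_k=-\frac{a^{ij}}{a^{ij}a^{jk}+a^{jk}a^{ki}+a^{ki}a^{ij}},
\label{eq:star}
\end{equation}
where the lower index denotes a shift \cite{NS97,BS08}. This map may be imposed
without contradiction on all 3-dimensional faces of a 4D cube. That property,
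called \emph{multidimensional consistency}, expresses the permutability of
Weingarten transformations and serves as the definition of integrability in
discrete differential geometry \cite{BS08}. In terms of a potential $\tau$,
the map \eqref{eq:star} becomes Miwa's discrete BKP equation \cite{Miw82}.
Huhnen-Venedey and Schief \cite{HS13} found that the same equation reappears
when A-nets are extended to hyperbolic nets: the weights of the hyperboloid
patches of a Weingarten pair turn out to be the potential $\tau$ itself.

A second system of this kind is the \emph{symmetric discrete Darboux system}
\begin{equation}
x^{ij}_k=\frac{x^{ij}-x^{ik}x^{jk}}{\sqrt{1-(x^{ik})^2}\,\sqrt{1-(x^{jk})^2}},
\qquad x^{ij}=x^{ji}.
\label{eq:darboux}
\end{equation}
It arises in the theory of circular nets \cite{KS98}, sends the sides of a
spherical triangle to its angles \cite{PS14}, and leads to the discrete CKP
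equation \cite{Kas96,Sch03}. Outside geometry, \eqref{eq:star} and
\eqref{eq:darboux} are the star-triangle transformations of electrical networks
and of the Ising model, and their consistency is known as the functional
version of Zamolodchikov's \emph{tetrahedron equation} \cite{Zam80,Kas96,KKS98}.
The recurrence of these two systems in unrelated settings raises the question
of whether there are any others.

In two dimensions, consistency has led to the classifications of
quad-equations \cite{ABS03} and of quadrirational maps \cite{ABS04}. In three
dimensions, with fields at vertices, Adler, Bobenko and Suris classified the
equations of octahedron type \cite{ABS12}, and Tsarev and Wolf treated
multi-affine equations with the symmetry of the cube \cite{TW08}. For fields on
faces, lists of tetrahedron maps have been derived from particular local
Yang--Baxter equations \cite{Ser98,KKS98}, and further examples continue to be
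found in this way \cite{IK23}. The work closest to ours is that of Petrera and
Suris \cite{PS17}. They characterized \eqref{eq:darboux} among power series
perturbations of the identity whose quadratic terms lie on one of two main
branches. Their ansatz does not contain \eqref{eq:star}. They left open both
the classification of maps that are not close to the identity and the case of
higher dimensions.

Our aim is to settle these two questions for all analytic maps that are
nondegenerate. In three dimensions, this means only that no minor of the
Jacobian matrix vanishes identically. The condition is the counterpart of the
irreducibility condition of \cite{ABS12}. As in that paper, we differentiate the
consistency conditions, separate variables, and classify modulo reparametrization
of the individual fields. The invariants that we use are of the type familiar
from web geometry \cite{BB38}.

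\paragraph{Structure and results.}
Section~\ref{sec:maps} contains the definitions and the relation to the
tetrahedron equation. In Section~\ref{sec:slopes}, we derive from consistency a
bilinear identity in which no compositions of unknown functions occur. In
Section~\ref{sec:indecomposable}, this identity is solved for indecomposable
maps, whose components cannot be written in the form $F(G(x,y),z)$. Here the
eight maps on the 4D cube may be unrelated to each other, and only
\eqref{eq:star} and \eqref{eq:darboux} survive
(Theorem~\ref{thm:indecomposable}). The main results are obtained in
Section~\ref{sec:classification}: \emph{a nondegenerate consistent 3D map is
equivalent to a linear map, to the star-triangle map or to the symmetric Darboux
system} (Theorem~\ref{thm:main}), and \emph{a nondegenerate consistent map of
dimension at least four is equivalent to a linear map}
(Theorem~\ref{thm:higher}). All proofs can be checked by hand.

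\section{Consistent maps}
\label{sec:maps}

We begin with a definition of maps and their consistency that does not
distinguish any vertex of the cube.

\paragraph{Notation.}
The vertices of the $m$-cube form the set $\{0,1\}^m$. Unit vectors $e_i$ are
added modulo $2$, and $\bar a=1-a$ for $a\in\{0,1\}$. A \emph{facet} is a face of
codimension one. A field is said to be \emph{at} a vertex if its face contains
that vertex.

\paragraph{Genericity assumption.}
All functions are holomorphic, and all computations take place near a generic
point. We write $f\ne0$ if $f$ does not vanish identically, and $f\sim g$ if
either both or neither of $f$ and $g$ vanish identically. Functions are called
independent if their differentials are generically independent.

\subsection{Maps with fields on faces}

\begin{definition}[Map / nondegeneracy]
An \emph{$m$D map} is a connected complex manifold of dimension $m$ together with
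$2m$ functions, called \emph{fields}, that are attached to the facets of the
$m$-cube. It is \emph{nondegenerate} if, for every edge of the cube, any $m$ of the
$m+1$ fields on the facets meeting this edge are independent. The equation
between these $m+1$ fields is called the \emph{edge relation}.
\end{definition}

The manifold is the graph of the possibly multivalued map that sends the fields
at one vertex to the fields at the opposite vertex. Nondegeneracy says that each
edge relation involves all of its variables. For $m=3$, it says that any three
of the six fields are independent, that is, no minor of the Jacobian matrix
vanishes identically.

\begin{definition}[Consistency / equivalence]
A \emph{consistent system of $m$D maps} is a connected complex manifold of
dimension $m(m+1)/2$ with one field for each $(m-1)$-dimensional face of the
$(m+1)$-cube, such that
\begin{enumerate}[i)]
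\item the fields at any vertex are independent,
\item among the $2m$ fields of any facet, no more than $m$ are independent.
\end{enumerate}
Locally, each facet then carries an $m$D map. Two maps, or two systems, are
\emph{equivalent} if they agree locally after each field has been replaced by an
invertible function of that field alone. A single $m$D map is \emph{consistent}
if there is a consistent system in which each facet, identified with the
$m$-cube by deleting the constant coordinate, is equivalent to a piece of this
map.
\label{def:consistency}
\end{definition}

For a nondegenerate 3D map, this covers the usual requirement
$(x^{ij}_k)_l=(x^{ij}_l)_k$, with the same map acting in all directions
$i<j<k$. Indeed, the six initial values are coordinates on the manifold. The
six fields at any other vertex locally determine all the fields and are
therefore independent as well.

\begin{remark}
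The assumption that all facets carry the same map is used in only one way: a
differential identity that is invariant under equivalence and holds on one facet
holds on all facets, by analytic continuation. The same is true for generic
members of a connected holomorphic family of maps. Our results therefore also
apply to maps that depend on lattice parameters, for generic values of the
parameters.
\label{rem:uniform}
\end{remark}

\subsection{The tetrahedron equation}

A nondegenerate 3D map may be read as
\[
R:(x^{12},x^{13}_2,x^{23})\mapsto(x^{12}_3,x^{13},x^{23}_1).
\]
On the 4D cube, start with the six fields
$x^{12},x^{13}_2,x^{23},x^{14}_{23},x^{24}_3,x^{34}$. Apply $R$ to the direction
triples $123$, $124$, $134$, $234$, first in this order and then in the opposite
order. The two sequences together use each of the eight facets once, and both
end with the fields
$x^{12}_{34},x^{13}_4,x^{23}_{14},x^{14},x^{24}_1,x^{34}_{12}$. Their agreement is
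the tetrahedron equation
\begin{equation}
R_{123}\circ R_{145}\circ R_{246}\circ R_{356}
=R_{356}\circ R_{246}\circ R_{145}\circ R_{123},
\label{eq:tetra}
\end{equation}
in which the indices now refer to the six arguments. Thus, every nondegenerate
solution of \eqref{eq:tetra} is a consistent 3D map. The $m$-simplex equation
corresponds to consistent $m$D maps in the same way \cite{KST14}.

Some nondegeneracy assumption is needed in order to obtain a finite list. For
example, $R(x,y,z)=(f(x),f(y),f(z))$ solves \eqref{eq:tetra} for every function
$f$.

\section{Consistency in terms of slopes}
\label{sec:slopes}

Since fields matter only up to reparametrization, we describe them by the
slopes of their level sets.

\subsection{Slopes on a single cube}

Let $x,y,z$ be the fields at a vertex of a nondegenerate 3D map, in any order,
and let $\bar x,\bar y,\bar z$ be the opposite fields. Using $x,y,z$ as
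coordinates, we define the \emph{slopes} $A$ and $Q$ by
\[
A^x_y=\frac{\pa_y\bar x}{\pa_x\bar x},\qquad
(\pa_z+Q^x_z\pa_x+Q^y_z\pa_y)\,\bar x=(\pa_z+Q^x_z\pa_x+Q^y_z\pa_y)\,\bar y=0 .
\]
For an $m$D map, the same definitions apply to any three fields at a vertex,
with the remaining fields at that vertex held fixed. The slopes $A^x_y,A^x_z$
determine $\bar x$ up to reparametrization. By definition,
\begin{equation}
A^x_z+Q^x_z+A^x_yQ^y_z=0 .
\label{eq:AQ}
\end{equation}
The vector fields $\pa_y-A^x_y\pa_x$ and $\pa_z-A^x_z\pa_x$ commute, so that
\begin{equation}
\pa_zA^x_y-\pa_yA^x_z=A^x_z\,\pa_xA^x_y-A^x_y\,\pa_xA^x_z .
\label{eq:flat}
\end{equation}
If $\hat A$ denotes the slopes at the neighbouring vertex with fields
$x,\bar y,z$, then
\begin{equation}
Q^x_z(x,y,z)=-\hat A^x_z(x,\bar y,z).
\label{eq:corner}
\end{equation}
By nondegeneracy, none of the slopes vanishes identically.

We call an edge relation \emph{additive} if, after reparametrization, it states
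that one of its fields is the sum of the others.

\begin{lemma}[Splitting of an edge relation]
Let $x$ and $\bar x$ be the fields on the two facets transversal to an edge, and
let $y,z$ be two of the fields on the facets containing it.
\begin{enumerate}[i)]
\item The slopes at the two ends of the edge satisfy
$\pa_zA^x_y\sim\pa_yA^{\bar x}_z$.
\item The edge relation is additive if and only if $\pa_zA^x_y=0$ for all
choices of $y$ and $z$.
\end{enumerate}
\label{lem:split}
\end{lemma}

\begin{proof}
i) Fix any further fields. The condition $\pa_zA^x_y=0$ says that the level
curves of $\bar x$ in the $(x,y)$-plane do not depend on $z$. This means that the
relation has the form $G(x,y)=H(\bar x,z)$, which is symmetric under
$(x,y)\leftrightarrow(\bar x,z)$.

ii) Necessity is clear. Conversely, if each $A^x_y$ depends on $x$ and $y$ only,
then \eqref{eq:flat} shows that $A^x_y/A^x_z$ is independent of $x$. Hence
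$A^x_y=g'(y)/f'(x)$, $A^x_z=h'(z)/f'(x)$ and so on, with a common function $f$.
Thus $\bar x$ is a function of $f(x)+g(y)+h(z)+\cdots$.
\end{proof}

\begin{lemma}[Criterion for linearity]
Consider a vertex of a nondegenerate $m$D map, $m\ge3$, at which all edge
relations are additive. Suppose that, for any two fields $x,y$ at this vertex,
the slope $A^x_{\bar y}$ at the neighbouring vertex is independent of some third
field $z$. Then the map is equivalent to a linear map.
\label{lem:linear}
\end{lemma}

\begin{proof}
Write $\bar x=f(x)+g(y)+\cdots$ and $\bar y=\tilde f(x)+\tilde g(y)+\cdots$. Then
\[
1/A^x_{\bar y}=f'\tilde g'/g'-\tilde f' .
\]
For fixed $x$ and $\bar y$, the field $y$ varies with $z$, so $\tilde g'/g'$ is
constant. Each field $y$ therefore enters all components linearly through the
single function $\tilde g(y)$.
\end{proof}

\begin{definition}[Indecomposable maps]
A nondegenerate 3D map is \emph{indecomposable} if $\pa_zA^x_y\ne0$ at every
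vertex and for every ordering of the three fields. Equivalently, no edge relation
has the form $G(x,y)=H(\bar x,z)$.
\end{definition}

\paragraph{The two examples.}
Put $x^{ij}=1/a^{ij}$ in \eqref{eq:star} and $(x,y,z)=(x^{ij},x^{jk},x^{ki})$ in
both systems. Then \eqref{eq:star} and \eqref{eq:darboux} become
\begin{align}
\bar x&=-\frac{x+y+z}{yz}, & A^x_y&=-\frac{x+z}{y},
\label{eq:modelB}\\
\bar x&=\frac{x-yz}{\sqrt{1-y^2}\sqrt{1-z^2}}, & A^x_y&=\frac{xy-z}{1-y^2},
\label{eq:modelC}
\end{align}
respectively. Both maps are nondegenerate and indecomposable, since all twelve
edge relations take these same forms in suitable variables. The inverse maps
coincide with the maps up to signs, which accounts for six edges. For
\eqref{eq:star}, with $(a,b,c)=(1/x,1/y,1/z)$, the other six relations are of the
type $\bar ac+\bar b(a+c)+1=0$. This is \eqref{eq:modelB} in the variables
$a,1/\bar b,c,\bar a$. For \eqref{eq:darboux}, they are of the type
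$\cot\alpha\sin\beta=\cot a\sin c-\cos c\cos\beta$ for a spherical triangle with
sides $a,b,c$ and angles $\alpha,\beta,\gamma$. This is \eqref{eq:modelC} in the
variables $\mathrm{i}\cot a,\cos\beta,\mathrm{i}\cot c,\mathrm{i}\cot\alpha$.

\subsection{The bilinear identity}

Consider a vertex $v$ of a consistent system of nondegenerate 3D maps, and let
$x^{ij}$ be the field on the $(i,j)$-square at $v$. For a permutation $ijkl$ of
$1234$, we label these fields by
\begin{equation}
u=x^{ij},\quad p=x^{ik},\quad q=x^{jk},\quad r=x^{il},\quad s=x^{jl},\quad t=x^{kl}.
\label{eq:labels}
\end{equation}
They are coordinates, and the four cubes at $v$ contain the triples
\[
(u,p,q),\qquad(u,r,s),\qquad(t,p,r),\qquad(t,q,s).
\]
The two indices of a slope determine its cube, and the slope depends only on
the corresponding triple.

\begin{lemma}[Bilinear identity]
In the labelling \eqref{eq:labels},
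\begin{equation}
A^u_pQ^p_t+A^u_qQ^q_t=A^u_rQ^r_t+A^u_sQ^s_t .
\label{eq:E}
\end{equation}
Consequently,
\begin{gather}
\pa_r(A^u_rQ^r_t)=A^u_p\,\pa_rQ^p_t-Q^s_t\,\pa_rA^u_s,
\label{eq:E1}\\
\pa_qA^u_p\cdot\pa_rQ^p_t=\pa_rA^u_s\cdot\pa_qQ^s_t .
\label{eq:E2}
\end{gather}
\end{lemma}

\begin{proof}
The fields at $v+e_k+e_l$ are $t,u_{kl},p_l,q_l,r_k,s_k$. Let $W$ be the
derivative with respect to $t$ in these coordinates. The field $u_k$ is a
function of $u_{kl},r_k,s_k$, and $u_l$ is a function of $u_{kl},p_l,q_l$. Hence
$Wu_k=Wu_l=0$. By definition, $Wp=Q^p_t$, and similarly for $q,r,s$. Expanding
$Wu_k=0$ and $Wu_l=0$ in the coordinates \eqref{eq:labels} now shows that both
sides of \eqref{eq:E} are equal to $-Wu$. Differentiation with respect to $r$
gives \eqref{eq:E1}, and a further differentiation with respect to $q$ gives
\eqref{eq:E2}.
\end{proof}

\section{Consistent systems of indecomposable maps}
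\label{sec:indecomposable}

Throughout this section, we consider a consistent system of eight
indecomposable 3D maps. No relation between the eight maps is assumed.

\subsection{Canonical coordinates}

The first step is to show that every field at a vertex carries a distinguished
affine structure, in which the slopes $A$ are rational.

\begin{lemma}[Normal form]
The six fields at the origin admit coordinates, unique up to affine changes,
with the following properties. In each of the four cubes, and for each ordering
of its fields,
\begin{equation}
A^x_y=\frac{z+\lambda^x_y\,xy+\mu^x_y\,x+\nu^x_y\,y+\kappa^x_y}{D^x_y(y)}
\label{eq:N1}
\end{equation}
with constants $\lambda,\mu,\nu,\kappa$. With the upper index $x$ omitted,
\begin{equation}
D_z-D_y=(\lambda_yy+\mu_y)(y+\nu_zz+\kappa_z)-(\lambda_zz+\mu_z)(z+\nu_yy+\kappa_y).
\label{eq:N2}
\end{equation}
In the labelling \eqref{eq:labels}, with the upper index $u$ omitted,
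\begin{equation}
\begin{aligned}
Q^p_t&=D_p\,(\theta r+\alpha_pp+\beta_p), &
Q^q_t&=D_q\,(\tilde\theta s+\alpha_qq+\beta_q),\\
Q^s_t&=D_s\,(\theta q+\alpha_ss+\beta_s), &
Q^r_t&=D_r\,(\tilde\theta p+\alpha_rr+\beta_r),
\end{aligned}
\label{eq:N3}
\end{equation}
where $\theta,\tilde\theta\ne0$ and the $\alpha,\beta$ are functions of $t$. For
$w\in\{p,q,r,s\}$,
\begin{equation}
\alpha_p+\alpha_q=\alpha_r+\alpha_s=0,\qquad \alpha_w\nu_w=0 .
\label{eq:N4}
\end{equation}
\end{lemma}

\begin{proof}
The four factors in \eqref{eq:E2} are nonzero by indecomposability and
\eqref{eq:corner}. Any two variables occur together in at most one of them.
Taking mixed derivatives of the logarithm of \eqref{eq:E2}, we see that each
factor is a product of functions of one variable. This applies to every
$\pa_zA^x_y$ and every $\pa_yQ^x_z$ at every vertex.

We may therefore parametrize $y$ so that $\pa_yQ^x_z$ is independent of $y$, and
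$\bar y$ so that $\pa_{\bar y}\hat A^x_z$ is independent of $\bar y$.
Differentiation of \eqref{eq:corner} then yields $\pa_y\bar y=f(x)g(z)$, that is,
\[
\bar y=f(x)g(z)\,y+h(x,z).
\]
Hence $A^y_x$ and $A^y_z$ are affine in $y$, while $\pa_zA^y_x$ and $\pa_xA^y_z$
are independent of $y$. A reparametrization $y\mapsto\phi(y)$ multiplies the
latter two nonzero functions by $\phi'$, so this property fixes $y$ up to an
affine change. In particular, the same coordinate is obtained if $x$ and $z$ are
interchanged. It is also the same for the two cubes containing $y$, because the
factors $\pa_qA^u_p$ and $\pa_rA^u_s$ in \eqref{eq:E2} depend on $u$ in the same
way.

We use these coordinates for all six fields. The right-hand side of
\eqref{eq:E2} is then independent of $u$ and $q$, so that
$\pa_qA^u_p=1/D_p(p)$ for some function $D_p$, and likewise for every slope $A$.
Equation \eqref{eq:E2} becomes $\pa_rQ^p_t/D_p=\pa_qQ^s_t/D_s$, and both sides
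must be a function $\theta(t)$. Interchanging $i$ and $j$ defines $\tilde\theta$.
Thus \eqref{eq:E} reads
\[
(q+L_p)(\theta r+K_p)+(p+L_q)(\tilde\theta s+K_q)
=(s+L_r)(\tilde\theta p+K_r)+(r+L_s)(\theta q+K_s),
\]
where $L_w=L_w(u,w)$ is affine in $u$ and $K_w=K_w(t,w)$. Let a prime denote the
derivative with respect to $w$. The mixed derivatives with respect to the pairs
$pr$, $qs$, $pq$ and $rs$ give
\[
\theta L_p'=\tilde\theta L_r',\qquad \tilde\theta L_q'=\theta L_s',\qquad
K_p'+K_q'=0,\qquad K_r'+K_s'=0 .
\]
By separation of variables, $L_w$ and $K_w$ are affine in $w$. The second
derivative with respect to $w$ then gives $L_w'K_w'=0$. This proves
\eqref{eq:N1}, \eqref{eq:N3} and \eqref{eq:N4}. Finally, \eqref{eq:N2} is
\eqref{eq:flat} for the slopes \eqref{eq:N1}.
\end{proof}

By \eqref{eq:N2}, each \emph{denominator} $D^x_y$ is a polynomial of degree at
most two, with $y^2$-coefficient $-\lambda^x_y$. Each field is the argument of
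four denominators, two in each of its cubes.

\begin{lemma}[Degree count]
In a cube with fields $x,y,z$, write $Q^y_z=\rho(y)(\theta x+\alpha y+\beta)$ as
in \eqref{eq:N3}, so that $\rho$ is a denominator of the other cube containing
$y$. Then at most one of $\lambda^x_yx+\nu^x_y$ and $\alpha$ is nonzero. If one
of them is nonzero, then $\rho/D^x_y$ is constant.
\label{lem:degree}
\end{lemma}

\begin{proof}
By \eqref{eq:AQ}, the product
\[
A^x_yQ^y_z=\frac{\rho(y)}{D^x_y(y)}
\bigl(z+(\lambda^x_yx+\nu^x_y)y+\mu^x_yx+\kappa^x_y\bigr)(\theta x+\alpha y+\beta)
\]
is a polynomial in $y$ of degree at most one. If the second factor depends on
$y$, its zero moves with $z$. If the third factor depends on $y$, its zero moves
with $x$. Neither zero can be cancelled by the first factor. So at most one of
them occurs, and in that case the first factor has neither zeros nor poles.
\end{proof}

\subsection{The three possible degrees}

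We distinguish cases according to the highest degree of a denominator.

\begin{lemma}[Quadratic denominators]
If some $\lambda^x_y$ is nonzero, then the slopes $A$ at the origin are, after
affine changes of the fields, those of the Darboux system \eqref{eq:darboux}.
\label{lem:quadratic}
\end{lemma}

\begin{proof}
We omit the upper index $x$ and translate $x,y,z$ so that
$\mu_y=\nu_y=\kappa_y=0$. The $yz$-coefficient of \eqref{eq:N2} gives $\nu_z=0$.
By Lemma~\ref{lem:degree}, we may write $Q^y_z=D_y\,(\theta x+\beta)$, and
\eqref{eq:AQ} becomes
\[
-D_zQ^x_z=y\bigl(1+\lambda_yD_z\,x(\theta x+\beta)\bigr)
+\bigl(\lambda_zxz+\mu_zx+\kappa_z+zD_z(\theta x+\beta)\bigr).
\]
On the other hand, $Q^x_z=\tilde\rho(x)(\tilde\theta y+\tilde\alpha x+\tilde\beta)$,
where $\tilde\rho$ is a denominator of the other cube containing $x$. Comparing
the coefficients of $y$, we find that $\tilde\rho$ is quadratic and that
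$\theta D_z$ and $\beta D_z$ are constant. The term without $y$ is affine in $x$
and divisible by $\tilde\rho$, so it vanishes. This gives
$\mu_z=\kappa_z=\beta=0$ and $\lambda_z=-\theta D_z\ne0$. Together with
\eqref{eq:N2}, we obtain
\begin{equation}
\begin{gathered}
A^x_y=\frac{z+\lambda_yxy}{e-\lambda_yy^2},\qquad
A^x_z=\frac{y+\lambda_zxz}{e-\lambda_zz^2},\\
Q^y_z=-\lambda_zx\,\frac{e-\lambda_yy^2}{e-\lambda_zz^2},\qquad
Q^x_z=-y\,\frac{1-\lambda_y\lambda_zx^2}{e-\lambda_zz^2}
\end{gathered}
\label{eq:caseC}
\end{equation}
with a constant $e$. The $y^2$-coefficient of $A^y_z+Q^y_z+A^y_xQ^x_z=0$ now reads
\[
\frac{\lambda^y_xx+\mu^y_x}{D^y_x}=\frac{\lambda_y\lambda_zx}{1-\lambda_y\lambda_zx^2}.
\]
Hence $D^y_x$ is proportional to $1-\lambda_y\lambda_zx^2$. The same holds for
$\tilde\rho$ and, by the symmetry between $y$ and $z$, for $D^z_x$.

Thus, if $D^x_y$ is quadratic, then so are $D^x_z$, $D^y_x$ and a denominator of
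the other cube containing $x$. Repeating the argument, we see that all
denominators are quadratic and that the four denominators of each field have the
same two distinct roots. We move these roots to $\pm1$. This is compatible with
the translations made above, which centred $D^x_y$, $D^x_z$ and $D^y_x$. In
\eqref{eq:caseC}, we then have $\lambda_y=\lambda_z=e=\pm1$, so that
\[
A^x_y=\frac{xy+ez}{1-y^2},\qquad
Q^x_z=-ey\,\frac{1-x^2}{1-z^2},\qquad
Q^y_z=-ex\,\frac{1-y^2}{1-z^2}.
\]
The last two formulae show that the sign $e$ is the same if we start from $y$
instead of $x$, so it belongs to the cube. By \eqref{eq:E2}, the product of the
four signs is $1$. Changing the sign of a field changes the signs of its two
cubes, and any two of the cubes share a field. We may therefore achieve $e=-1$
in all four cubes, which is \eqref{eq:modelC}.
\end{proof}

If all $\lambda$ vanish, then \eqref{eq:N2} shows that
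\begin{equation}
D^x_y=(\mu^x_z\nu^x_y-\mu^x_y)\,y+\text{const}.
\label{eq:slopeD}
\end{equation}

\begin{lemma}[Linear denominators]
If all $\lambda^x_y$ vanish and some $\mu^x_y$ is nonzero, then the slopes $A$
at the origin are, after affine changes of the fields, those of the
star-triangle map \eqref{eq:star} in the variables $x^{ij}=1/a^{ij}$.
\label{lem:lineardenominators}
\end{lemma}

\begin{proof}
\emph{Step 1: all $\mu$ are nonzero.} The coefficients of $ur$, $up$ and $uq$ in
\eqref{eq:E} give
\begin{equation}
\mu_p\theta=\mu_r\alpha_r,\qquad \mu_p\alpha_p=\mu_r\tilde\theta,\qquad
\mu_q\alpha_q=\mu_s\theta .
\label{eq:mu}
\end{equation}
Suppose that $\mu^u_p\ne0$. Then $\mu_r,\alpha_r,\alpha_p\ne0$. By
\eqref{eq:N4}, $\nu_p=\nu_r=0$, and by \eqref{eq:slopeD} the denominators $D_p$
and $D_r$ have degree one.

We rename $(p,r,t)$ as $(x,y,z)$. Lemma~\ref{lem:degree} shows that
$\nu^x_y=\nu^y_x=0$ and that $D^x_y$ and $D^y_x$ are proportional to $D_r$ and
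$D_p$ respectively. In particular, $\mu^x_y$ and $\mu^y_x$ are nonzero. After
affine changes of $x$ and $y$,
\[
A^x_y=-\frac{z+x+\kappa}{y},\qquad A^y_x=-\frac{z+y+\tilde\kappa}{x}.
\]
Since $A^x_z$ has total degree one in $x,y$, equations \eqref{eq:AQ} and
\eqref{eq:N3} give
\[
Q^x_z=x(\alpha x+\theta y+\beta),\qquad Q^y_z=y(\alpha x+\theta y+\tilde\beta).
\]
The coefficients are functions of $z$, with $\alpha$ and $\theta$ constant
multiples of the former $\alpha_p$ and $\theta$. It follows that
\begin{equation}
\begin{aligned}
A^x_z&=(z+\kappa)(\alpha x+\theta y+\tilde\beta)+(\tilde\beta-\beta)x,\\
A^y_z&=(z+\tilde\kappa)(\alpha x+\theta y+\beta)+(\beta-\tilde\beta)y .
\end{aligned}
\label{eq:caseB}
\end{equation}
In particular, $(z+\kappa)\theta=1/D^x_z$ and $(z+\tilde\kappa)\alpha=1/D^y_z$.
The conditions \eqref{eq:flat} for $\bar x$ and $\bar y$ reduce to
\[
\pa_xA^x_z=\tilde\beta-\frac1{z+\kappa},\qquad
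\pa_yA^y_z=\beta-\frac1{z+\tilde\kappa}.
\]
The second of these says that
$\tilde\beta=(z+\tilde\kappa)\theta+1/(z+\tilde\kappa)$, and the first becomes
\begin{equation}
\frac{\mu^x_z}{D^x_z}=\frac{z+\tilde\kappa}{(z+\kappa)D^x_z}
+\frac1{z+\tilde\kappa}-\frac1{z+\kappa}.
\label{eq:keyB}
\end{equation}
If $\mu^x_z$ were zero, we would have
$(z+\tilde\kappa)^2=(\tilde\kappa-\kappa)D^x_z$, contrary to \eqref{eq:slopeD}.

We have shown that $\mu^u_p\ne0$ implies $\mu^u_r,\mu^p_r,\mu^p_t\ne0$. If the
pair $(x^{ij},x^{ik})$ is recorded as the word $ijk$, these implications lead
from $ijk$ to $ijl$, $ikl$ and $kil$. The first two moves reach all words
beginning with $i$, and the third changes the first letter. Hence all $\mu$ are
nonzero and all $\nu$ vanish. The above computation then applies to every cube
and every ordering of its fields.

\emph{Step 2: a single cube.} Translate $z$ so that $D^x_z=-\mu^x_zz$. The
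behaviour of \eqref{eq:keyB} as $z\to\infty$ gives $\mu^x_z=1$. The equation then
reduces to $(\tilde\kappa-\kappa)(2z+\tilde\kappa)=0$, so that
$\tilde\kappa=\kappa$. By symmetry, $\mu^y_z=1$. By \eqref{eq:N4} and
\eqref{eq:mu}, the ratio $\alpha/\theta$ is constant, and therefore
$D^y_z=D^x_z=-z$. It follows that $\alpha=\theta$ and
$\beta=\tilde\beta=\kappa\theta$, that is,
\begin{equation}
A^x_y=-\frac{S-y}{y},\quad A^x_z=-\frac{S-z}{z},\quad
Q^x_z=-\frac{x(S-z)}{z(z+\kappa)},\qquad S=x+y+z+\kappa,
\label{eq:cubeB}
\end{equation}
together with the same formulae with $x$ and $y$ interchanged. Up to
reparametrization, $\bar x=S/(yz)$ and $\bar y=S/(xz)$.

Any of the three fields may play the role of $z$, so the two denominators of a
field within one cube always have the same root. By Step~1, this root is also the
same in the two cubes containing the field, and we take it as origin. The slopes
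of $\bar x$ determine the affine function $S$ up to a factor. Interchanging the
roles of $y$ and $z$ thus gives $\bar z=S/(xy)$ with the same $S$.

\emph{Step 3: the four cubes.} After scaling $p,q,r,s$, the four functions $S$
are
\[
u+p+q+\kappa_1,\qquad u+r+s+\kappa_2,\qquad t+U(p,r),\qquad t+V(q,s),
\]
where $U$ and $V$ are nonconstant affine functions with constant terms
$\kappa_3$ and $\kappa_4$. With $\delta=\kappa_1-\kappa_2$, substitution of
\eqref{eq:cubeB} into \eqref{eq:E} gives
\[
\frac{(q-s+\delta)\,U}{t+\kappa_3}+\frac{(p-r+\delta)\,V}{t+\kappa_4}=0 .
\]
Hence $\kappa_3=\kappa_4$, $U=c(p-r+\delta)$ and $V=-c(q-s+\delta)$ for a constant
$c\ne0$. The constant terms show that $\kappa_3=-\kappa_4$, so both vanish. Any
cube can be the third one, so all $\kappa_n$ vanish. After scaling $t$, the four
functions are
\[
u+p+q,\qquad u+r+s,\qquad t+p-r,\qquad t-q+s .
\]
For $(u,p,q,r,s,t)=(x^{12},x^{31},x^{23},x^{41},x^{24},x^{43})$ and
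$x^{ij}=-x^{ji}$, these are the sums $x^{ij}+x^{jk}+x^{ki}$ of \eqref{eq:modelB}.
\end{proof}

\begin{lemma}[Constant denominators]
The coefficients $\lambda^x_y$ and $\mu^x_y$ cannot all vanish.
\label{lem:constant}
\end{lemma}

\begin{proof}
Suppose that they do. By \eqref{eq:N2}, $D^x_y=D^x_z$ is a constant $D^x$. The
$xy$-coefficient of \eqref{eq:AQ} gives $\nu^x_y=0$. Thus
$A^x_y=(z+\kappa)/D^x$ and $A^y_x=(z+\tilde\kappa)/D^y$, while $\pa_xA^x_z=0$ and
$\pa_xA^y_z=1/D^y$. Differentiating \eqref{eq:AQ} and its counterpart for $\bar y$
with respect to $x$, we find
\[
\pa_xQ^x_z=\frac{z+\kappa}{D^xD^y-(z+\kappa)(z+\tilde\kappa)}
=-\frac1z+O(z^{-2}),\qquad z\to\infty .
\]
This holds for both $\pa_pQ^p_t$ and $\pa_qQ^q_t$. However, their sum is
$D^u(\alpha_p+\alpha_q)=0$ by \eqref{eq:N4}, a contradiction.
\end{proof}

Combining the three cases, we obtain

\begin{theorem}
Every consistent system of eight indecomposable 3D maps is equivalent to the
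star-triangle system \eqref{eq:star} or to the symmetric Darboux system
\eqref{eq:darboux}.
\label{thm:indecomposable}
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:quadratic}--\ref{lem:constant}, we may assume that the slopes
$A$ at the origin are those of one of the two systems. The twelve fields
$x^{ij}_k$ then agree with those of that system up to reparametrization. They
provide coordinates on the four cubes that do not contain the origin. By
Definition~\ref{def:consistency}, i), the spans of the differentials of the
fields in two adjacent cubes meet in a line, which is spanned by the differential
of their common field. Hence the six fields $x^{ij}_{kl}$ also agree up to
reparametrization.
\end{proof}

\section{Classification of nondegenerate consistent maps}
\label{sec:classification}

We now drop indecomposability and assume instead that all facets carry the same
nondegenerate map.

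\subsection{Three-dimensional maps}

Our goal is to show that such a map is either linear or indecomposable. At a
vertex $v$, in the labelling \eqref{eq:labels}, put $[ijk]_v=\pa_qA^u_p$. In view
of \eqref{eq:corner},
\[
\pa_rQ^p_t\sim[kil]_{v+e_k},\qquad \pa_rA^u_s=[jil]_v,\qquad
\pa_qQ^s_t\sim[ljk]_{v+e_l}.
\]
Lemma~\ref{lem:split} and \eqref{eq:E2} therefore state that
\begin{equation}
[ijk]_v\sim[jik]_{v+e_k},\qquad
[ijk]_v\,[kil]_{v+e_k}\sim[jil]_v\,[ljk]_{v+e_l}.
\label{eq:rule}
\end{equation}
Whether $[ijk]_v$ vanishes depends only on the relative order of $i,j,k$ and on
the three corresponding coordinates of $v$ (Remark~\ref{rem:uniform}). By the
first rule, it suffices to consider the 24 quantities
\[
X(abc)=[231]_{(a,b,c)},\qquad Y(abc)=[132]_{(a,b,c)},\qquad Z(abc)=[123]_{(a,b,c)}
\]
on a single cube. From now on, $x=x^{23}$, $y=x^{13}$ and $z=x^{12}$ denote the
fields at the vertex $000$ of this cube. Thus $X$, $Y$ and $Z$ stand for
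$\pa_yA^x_z$, $\pa_xA^y_z$ and $\pa_xA^z_y$, where $x$, $y$ or $z$ is barred if
$a$, $b$ or $c$, respectively, equals $1$.

We need seven instances of the second rule. They hold for all
$a,b,c,d\in\{0,1\}$ and are listed with the permutation $ijkl$ and the vertex $v$
that produce them:
\begin{align}
&3412,\ (a,\bar b,c,d): & X(acd)\,Y(\bar a\bar bc)&\sim X(bcd)\,X(abd),\tag{R1}\label{R1}\\
&3421,\ (a,b,c,d): & X(bcd)\,X(a\bar bc)&\sim X(\bar acd)\,Y(\bar abd),\tag{R2}\label{R2}\\
&1432,\ (a,\bar b,c,d): & Y(acd)\,Y(ab\bar c)&\sim Y(abd)\,Y(bcd),\tag{R3}\label{R3}\\
&1234,\ (a,b,c,\bar d): & Z(abc)\,Z(a\bar cd)&\sim Z(abd)\,Y(b\bar cd),\tag{R4}\label{R4}\\
&1243,\ (a,b,\bar c,\bar d): & Z(ab\bar d)\,Y(acd)&\sim Z(abc)\,Z(bcd),\tag{R5}\label{R5}\\
&1423,\ (a,b,\bar c,d): & Y(abd)\,Z(a\bar bc)&\sim Y(acd)\,X(bcd),\tag{R6}\label{R6}\\
&1324,\ (a,b,c,\bar d): & Y(abc)\,Z(a\bar bd)&\sim Z(acd)\,X(\bar bcd).\tag{R7}\label{R7}
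\end{align}

\begin{lemma}
If $Y(001)=Y(110)=0$, then the map is equivalent to a linear map.
\label{lem:case1}
\end{lemma}

\begin{proof}
We specialize the rules so that one side is a square. Rule \eqref{R1} with
$a=b=c$ gives $X(aad)=0$, and \eqref{R2} with $abcd=1100$ then gives $X(100)=0$.
Rule \eqref{R3} with $0000$ and $0110$ gives $Y(000)=Y(010)=0$. Rule \eqref{R4}
with $b=\bar c$ and $d=c$ gives $Z(a\bar cc)=0$, and \eqref{R5} with $0000$ gives
$Z(000)=0$.

By Lemma~\ref{lem:split}, the three edge relations at $000$ are additive. By the
same lemma, the vanishing of
\[
X(001),\quad X(110),\quad Y(001),\quad Y(110),\quad Z(010),\quad Z(101)
\]
means that $A^x_{\bar z}$, $A^x_{\bar y}$, $A^y_{\bar z}$, $A^y_{\bar x}$,
$A^z_{\bar y}$ and $A^z_{\bar x}$, respectively, are independent of the third
field. Lemma~\ref{lem:linear} applies.
\end{proof}

\begin{lemma}
If $Y(001)\ne0$, then $Y(011)\ne0$.
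\label{lem:case2}
\end{lemma}

\begin{proof}
Suppose that $Y(011)=0$. Rule \eqref{R6} with $abcd=0011$ gives $Z(011)=0$.

We first apply \eqref{eq:E1} with $ijkl=1423$ at $v=(0,0,0,1)$. Here
$\pa_rQ^p_t\sim Z(011)$ and $\pa_rA^u_s\sim Y(011)$, so that $A^u_rQ^r_t$ is
independent of $r$. Hence $A^u_r$ is a function of $r$ times a function of $u$
and $s$. This is a property of the slope $A^y_{\bar z}$ at the vertex $001$ of our
map, and it holds on every facet by Remark~\ref{rem:uniform}.

Next, we apply \eqref{eq:E1} with $1423$ at $(0,1,0,1)$ and with $1432$ at
$(0,0,1,1)$. In both cases, the cube $(u,r,s)$ is again seen from its vertex
$001$. Thus $\pa_rA^u_s=0$, and we may parametrize $r$ so that $\pa_rA^u_r=0$.
This leaves
\[
A^u_r\,\pa_rQ^r_t=A^u_p\,\pa_rQ^p_t .
\]
Only $A^u_r$ can depend on $s$, and it does, because $\pa_sA^u_r\sim Y(001)$. So
both sides vanish. In the two cases, $\pa_rQ^p_t=0$ means that $Z(001)=0$ and
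$Y(010)=0$ respectively. Rule \eqref{R5} with $0000$ now gives $Z(000)=0$.

By Lemma~\ref{lem:split}, we may assume that $\bar z=x+y+z$. At the vertex $000$,
the conditions $Y(011)=Z(011)=0$ say that $\pa_zQ^y_x=\pa_yQ^z_x=0$, and
\eqref{eq:AQ} reads $1+Q^z_x+Q^y_x=0$. Hence $Q^y_x=-K'(x)$ and $Q^z_x=K'(x)-1$
for a function $K$ with $K'\ne0,1$. It follows that $\bar y$ is a function of
\[
w=y+K(x),\qquad \tilde w=z+x-K(x).
\]
We write $d\bar y$ as a multiple of $dw+\sigma\,d\tilde w$. Then
$A^y_x=K'+(1-K')\sigma$. This slope is independent of $z$ because $Y(010)=0$, so
that $\sigma=\sigma(w)$. At the vertices $000$, $001$ and $011$ respectively, we
find
\[
A^y_z=\sigma,\qquad A^y_{\bar z}=\frac{\sigma}{1-\sigma},\qquad
A^{\bar z}_x=-(1-K')(1-\sigma).
\]
Consequently, each of $Y(000)$, $Y(001)$ and
$Z(010)\sim\pa_{\bar y}A^{\bar z}_x$ vanishes precisely if $\sigma$ is constant.
Since $Y(001)\ne0$, all three are nonzero. Rule \eqref{R7} with $0000$ then gives
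$Z(000)\ne0$, a contradiction.
\end{proof}

\begin{lemma}
If $Y(001)\ne0$ and $Y(011)\ne0$, then the map is indecomposable.
\label{lem:case3}
\end{lemma}

\begin{proof}
Apply \eqref{R3} successively with $abcd=0101$, $0011$, $0100$, $0110$ and
$1100$. This shows in turn that $Y(101)$, then $Y(000)$, then $Y(010)$ and
$Y(100)$, then $Y(110)$, and finally $Y(111)$ are nonzero. With all $Y$ nonzero,
\eqref{R6} and \eqref{R1} become
\[
Z(a\bar bc)\sim X(bcd),\qquad X(acd)\sim X(bcd)\,X(abd).
\]
By the first relation, the vanishing of $X$ does not depend on its last
argument. By the second, a nonzero $X$ remains nonzero if its first or second
argument is changed. So the sixteen quantities $X$ and $Z$ are either all
nonzero, as claimed, or all zero.

Suppose that they are all zero. As before, we may assume that $\bar z=x+y+z$.
Then $\pa_yQ^z_x=0$ and $1+Q^z_x+Q^y_x=0$, so that $\pa_yQ^y_x=0$. We apply
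\eqref{eq:E1} with $ijkl=1423$ at the origin, where $(t,r,p)=(x,y,z)$, and obtain
\[
Q^r_t\,\pa_rA^u_r=-Q^s_t\,\pa_rA^u_s .
\]
The right-hand side is nonzero, since $\pa_rA^u_s\sim Y(010)$. All factors other
than $Q^r_t$ are independent of $p$. Hence $\pa_pQ^r_t=0$, which contradicts
$\pa_pQ^r_t\sim Y(011)$.
\end{proof}

We arrive at the main result.

\begin{theorem}[Classification of tetrahedron maps]
Every nondegenerate consistent 3D map, and in particular every nondegenerate
scalar holomorphic solution of the tetrahedron equation \eqref{eq:tetra}, is
equivalent to
\begin{enumerate}[\quad i)]
\item a linear map, or
\item the star-triangle map \eqref{eq:star}, or
\item the symmetric discrete Darboux system \eqref{eq:darboux}.
\end{enumerate}
\label{thm:main}
\end{theorem}

\begin{proof}
If the map is not equivalent to a linear one, then $Y(001)$ or $Y(110)$ is
nonzero by Lemma~\ref{lem:case1}. Reflection in the centre of the cube
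interchanges these two quantities and preserves both consistency and
indecomposability. Lemmas~\ref{lem:case2} and \ref{lem:case3} therefore show that
the map is indecomposable, and Theorem~\ref{thm:indecomposable} applies.
\end{proof}

\begin{remark}
The systems \eqref{eq:star} and \eqref{eq:darboux} admit potentials defined by
$a^{ij}=\tau_i\tau_j/(\tau\tau_{ij})$, $i<j$, and by
$1-(x^{ij})^2=\tau\tau_{ij}/(\tau_i\tau_j)$, which satisfy the discrete BKP and
CKP equations \cite{HS13,Kas96,Sch03}. For a nonlinearizable nondegenerate
scalar map, the existence of a $\tau$-function is thus a consequence of
consistency.
\end{remark}

\subsection{Maps of higher dimension}

Consider a consistent system of nondegenerate $m$D maps, $m\ge4$. At a vertex
$v$, let $F_i$ be the facet normal to the direction $i$, and let $y^{ij}$ be the
field on $F_i\cap F_j$.

\begin{lemma}
Let $i,j,k$ be distinct. Consider the edge of $F_i$ in the direction $j$ at $v$
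and the edge of $F_k$ in the direction $i$ at $v+e_j$. At least one of the two
corresponding edge relations is additive.
\label{lem:higher}
\end{lemma}

\begin{proof}
Choose a fourth direction $l$ and fix the fields on all facets $F_h$ with
$h\notin\{i,j,k,l\}$. What remains is a consistent system of nondegenerate 3D
maps. Hence \eqref{eq:E} holds with
\[
(u,p,q,r,s,t)=(y^{ij},y^{ik},y^{il},y^{jk},y^{jl},y^{kl}),
\]
and its four cubes lie in $F_i,F_j,F_k,F_l$. For a fifth direction $h$, the field
$z=y^{ih}$ enters \eqref{eq:E} only through $A^u_p$ and $A^u_q$. Therefore,
\begin{equation}
Q^p_t\,\pa_zA^u_p+Q^q_t\,\pa_zA^u_q=0 .
\label{eq:higher}
\end{equation}
In particular, $\pa_zA^u_p\sim\pa_zA^u_q$. The same argument at the other end of
the edge, combined with Lemma~\ref{lem:split}, i), gives
$\pa_zA^u_p\sim\pa_qA^u_p$. At least three fields of $F_i$ lie on faces
containing the edge, so the quantities $\pa_zA^u_p$ belonging to this edge either
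all vanish or are all nonzero. This holds for every edge of every facet.

If the first edge relation is not additive, then \eqref{eq:higher} expresses
$Q^p_t/Q^q_t$ in terms of the fields on $F_i$. Hence $\pa_rQ^p_t=0$. By
\eqref{eq:corner}, one of the quantities belonging to the second edge vanishes.
So all of them do, and the second relation is additive by Lemma~\ref{lem:split}.
\end{proof}

\begin{theorem}
For $m\ge4$, every nondegenerate consistent $m$D map is equivalent to a linear
map.
\label{thm:higher}
\end{theorem}

\begin{proof}
Take an edge of the $m$-cube, say in the direction $n$. Put
$(i,j,k)=(n,n+1,n+2)$ if $n<m$, and $(i,j,k)=(m+1,m,m-1)$ if $n=m$. Choose $v$ so
that the first edge of Lemma~\ref{lem:higher} becomes the given edge when $F_i$
is identified with the $m$-cube. This leaves the $j$-th coordinate of $v$ free,
and we choose it to differ from the $k$-th. The second edge then becomes the same
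edge of the $m$-cube. Hence all edge relations are additive, and
Lemma~\ref{lem:linear} applies.
\end{proof}

Nonlinear solutions of the 4-simplex equation are known \cite{KR22}.
Theorem~\ref{thm:higher} shows that the scalar ones among them are necessarily
degenerate or linearizable.

\section{Perspectives}

Three questions are left open. First, our classification does not cover
degenerate maps. These include solutions with arbitrary functions, but also the
important map
\[
(x,y,z)\mapsto\Bigl(\frac{xy}{x+z},\ x+z,\ \frac{yz}{x+z}\Bigr)
\]
associated with Hirota's discrete KP equation \cite{Kas96}. The derivation of
\eqref{eq:E} does not require the slopes to be nonzero, so the identity remains
available for those degenerate maps that can be read from every vertex. Secondly,
for systems of eight unrelated maps we have assumed indecomposability, and we do
not know whether nondegeneracy suffices there. Finally, the same derivation gives
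a matrix identity for fields with several components. It would be interesting to
know whether, for two components, it singles out the full discrete Darboux system
of conjugate nets.

\end{document}
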